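\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{ex}{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{que}{Question}

\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\TT{\mathbb T}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\veps{\varepsilon}
\def\cB{\mathcal B}
\def\cG{\mathcal G}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cT{\mathcal T}

\begin{document}

\title{Lifshitz tails for degenerate analytic symbols in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82B44. Secondary 42B10, 47B80, 14P10.}

\begin{abstract}
We determine the Lifshitz exponent of the Anderson model $h(D)+V$ on $\ZZ^d$ for every real-analytic symbol $h$ and every $d$. It is the reciprocal of the largest Newton distance of $h$ in affine coordinates, which is the formula found by Klopp and Wolff for $d=2$. The main step is a sharp Bernstein inequality for functions with spectrum in a sublevel set of $h$. Its proof uses polynomial partitioning in phase space and semialgebraic geometry.
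\end{abstract}

\maketitle

\section{Introduction}
A prediction of Lifshitz, established for the Anderson model in \cite{Simon}, is that the integrated density of states of a random Schr\"odinger operator behaves like $\exp(-E^{-d/2})$ at distance $E$ from the bottom of the spectrum. The exponent $d/2$ reflects the quadratic minimum of the kinetic energy. We consider general kinetic energies, that is, operators
\[H=h(D)+V\qquad\text{on }\ell^2(\ZZ^d),\]
where the Fourier multiplier $h$ is real-analytic and non-constant on $\TT^d=\RR^d/2\pi\ZZ^d$, with $\min h=0$. Up to an additive constant, this covers every non-trivial self-adjoint convolution operator with exponentially decaying kernel. The variables $V(x)$ are independent, identically distributed, bounded, non-negative and not almost surely zero. We make the usual assumption
\begin{equation}\label{eq:law}
\log\big|\log\PP(V(0)\le E)\big|=o(|\log E|),\qquad E\to0^+,
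\end{equation}
which holds for Bernoulli and uniform distributions. The integrated density of states is
\[N(E)=\EE\,\big\langle \mathbf 1_{(-\infty,E]}(H)\delta_0,\delta_0\big\rangle .\]

The behaviour of $N$ at spectral edges has been studied by many authors (see the survey \cite{KM}). For non-degenerate edges, Klopp \cite{Klopp99} showed that the exponent $d/2$ persists. For $d=1$ he treated every analytic symbol \cite{Klopp98}, and the exponent is then that of the measure of $\{h\le E\}$; rougher symbols are considered in \cite{GRM}. Klopp and Wolff \cite{KW} solved the two-dimensional problem and discovered that the measure of $\{h\le E\}$ no longer gives the answer. Their exponent can be defined in any dimension.

\begin{defn}
A weight $w\in[0,\infty)^d$ is \emph{admissible} if there are $\xi_0\in\RR^d$ and $T\in GL_d(\RR)$ such that $w\cdot\beta\ge1$ for every monomial $\xi^\beta$ occurring in the Taylor series of $h(\xi_0+T\xi)$ at $0$. The \emph{Newton exponent} of $h$ is
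\[\alpha=\alpha(h)=\inf\{w_1+\cdots+w_d\,:\,w\text{ admissible}\}.\]
\end{defn}

Thus $1/\alpha$ is the largest Newton distance of $h$ at its zeros, when only linear changes of variables are allowed. For $d\ge3$, to our knowledge, even the existence of a Lifshitz exponent for a general $h$ has remained open. For instance, the lattice results of Kirsch and Klopp \cite[Sec.~1]{KK} require either a non-degenerate minimum or a random potential living in dimension at most two. Our main result removes both restrictions for the operator $H$.

\begin{thm}\label{thm:main}
For every $d\ge1$, the number $\alpha(h)$ is positive and rational, and
\[\lim_{E\to0^+}\frac{\log|\log N(E)|}{\log E}=-\alpha(h).\]
\end{thm}

A state of energy $E$ has its spectrum essentially in $\{h\le E\}$ and must live where $V$ is small. The problem is therefore to find the least number of sites on which such a function can concentrate. The Donoho--Stark inequality \cite{DS} gives the lower bound $|\{h\le E\}|^{-1}$, which is not sharp when the sublevel set is curved. The next theorem shows that the right quantity is the volume of the largest \emph{convex} subset of $\{h\le E\}$, which is $E^{\alpha+o(1)}$.

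\begin{thm}\label{thm:bernstein}
For every $\veps>0$ there are $q>2$ and $C$ such that
\[\|f\|_{\ell^q}\le C E^{(\alpha-\veps)(1/2-1/q)}\|f\|_{\ell^2}\]
whenever $0<E<1$ and $\widehat f$ is supported in $\{h\le E\}$.
\end{thm}

By H\"older's inequality, any set carrying half of the mass of such a function has at least $c_\veps E^{-\alpha+\veps}$ points. The exponent $\alpha$ cannot be increased, as we shall see in Section~\ref{sec:main}. Theorem~\ref{thm:bernstein} is in turn a consequence of a uniform estimate for polynomials.

\begin{thm}\label{thm:poly}
For all $d$ and $m$ there is $\sigma>0$ with the following property. Let $2<q<\infty$, $\veps>0$ and $R\ge2$, and let $p\ge1$ be a polynomial on $\RR^d$ of degree at most $m$ with coefficients bounded by $R$. If $f\in L^2(\RR^d)$ and $\widehat f$ is supported in $\{|\xi|\le1,\ p(\xi)\le2\}$, then
\[\|f\|_q\le C R^\veps\,\sup_K\frac{|K|^{1/2-1/q}}{(\sup_Kp)^\sigma}\,\|f\|_2 .\]
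Here $K$ ranges over the ellipsoids in $\RR^d$, and $C=C(d,m,q,\veps)$.
\end{thm}

The idea of the proof is as follows. A polynomial partition of a symplectic manifold of dimension $2k$ has about $D^{2k}$ cells, and an isotropic submanifold meets only $O(D^k)$ of them. This is exactly the balance needed to decompose an $L^2\to L^q$ estimate without loss. We use it to reduce the estimate to a single test function with polynomial phase on a curved box. That function is then analysed by taking its Fourier transform one variable at a time. Polynomial partitioning is due to Guth and Katz \cite{GK} and was brought into Fourier analysis by Guth \cite{Guth}. Katz and Rogers \cite{KR} used quantifier elimination and smooth parametrization in a related setting, and the use of curved boxes in phase space goes back to Fefferman and Phong \cite{Fef}.

\subsection*{Organization}
\begin{itemize}
\item In Section~\ref{sec:main} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:bernstein}.
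\item In Section~\ref{sec:bernstein} we deduce Theorem~\ref{thm:bernstein} from Theorem~\ref{thm:poly}.
\item Section~\ref{sec:prelim} collects the semialgebraic tools.
\item Section~\ref{sec:poly} proves Theorem~\ref{thm:poly}, assuming Lemmas~\ref{lem:key} and~\ref{lem:chirp}.
\item These two lemmas are proved in Sections~\ref{sec:key} and~\ref{sec:chirp}.
\item Section~\ref{sec:remarks} gives an example and a question.
\end{itemize}

\subsection*{Notation}
We write $X\ll Y$ or $X=O(Y)$ if $|X|\le CY$, and $X\asymp Y$ if $X\ll Y\ll X$. The constant may depend on fixed data such as $d,m,q,\veps$, but never on $E$, on $R$, or on the coefficients of a polynomial. A quantity is $O(L^{-\infty})$ if it is $O(L^{-n})$ for every $n$. We put $\theta=1/2-1/q$ and $1/q+1/q'=1$. A set or a map is \emph{controlled} if it is semialgebraic and can be described by $O(1)$ polynomials of degree $O(1)$ in $O(1)$ variables, with arbitrary coefficients.

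\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
If $w$ is admissible and $c>0$ is small, the absolute convergence of the Taylor series gives
\begin{equation}\label{eq:box}
h\le E/4\quad\text{on}\quad \xi_0+T\Big(\prod_j[-cE^{w_j},cE^{w_j}]\Big),\qquad 0<E<1.
\end{equation}
We first check that no convex set does essentially better.

\begin{lem}\label{lem:newton}
The infimum defining $\alpha$ is attained, and $\alpha$ is a rational number in $(0,d/2]$. If $K\subset\RR^d$ is convex, has diameter at most $1$, and $h\le E<1$ on $K$, then $|K|\ll E^{\alpha-\veps}$.
\end{lem}

\begin{proof}
Take a sequence of such sets with $E\to0$ and $|K|=E^{a+o(1)}$. We claim that there is an admissible weight with sum $a$. By John's theorem we may assume that the sets are rectangular boxes. Along a subsequence their centres converge in $\TT^d$, their axes converge, and their sides are $E^{w_j+o(1)}$, where $w_j\ge0$ and $\sum w_j=a$.

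Suppose that $w\cdot\beta<1$, and choose $\nu>0$ with $w\cdot\beta+\nu|\beta|<1$. Shrink the box by the factor $E^\nu$. On the smaller box, the Taylor polynomial of $h$ of degree $\lceil1/\nu\rceil$ at the centre is $O(E)$. Its coefficient of index $\beta$ is therefore $O(E^{1-w\cdot\beta-\nu|\beta|-o(1)})$, which tends to zero. Hence $w$ is admissible in the limiting coordinates.

The claim gives the volume bound. Applied to the boxes \eqref{eq:box}, it shows that the infimum is attained. In the optimal coordinates $\alpha$ is the value of a finite linear program with integer data, so it is rational. It is positive since $h\not\equiv0$, and $(1/2,\ldots,1/2)$ is always admissible.
\end{proof}

\subsection*{The lower bound}
Take an optimal weight, and let $f$ be a unit vector in $\ell^2(\ZZ^d)$ whose Fourier transform is a smooth bump adapted to the box \eqref{eq:box}. For every $n$,
\[|f(x)|\ll E^{\alpha/2}\big(1+\max_jE^{w_j}|(T^tx)_j|\big)^{-n}.\]
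Hence $\|f\|_{\ell^1}^2\ll E^{-\alpha}$, and $f$ has mass $O(E^2)$ outside a set $X$ of $O(E^{-\alpha-\veps})$ sites. If $V\le E/8$ on $X$ and $E$ is small, then $\langle Hf,f\rangle\le E/2$, so that $\|\mathbf 1_{(-\infty,E]}(H)f\|^2\ge1/2$. By the triangle inequality and stationarity,
\[\tfrac12\PP(V(0)\le E/8)^{\# X}\le\EE\|\mathbf 1_{(-\infty,E]}(H)f\|^2\le\|f\|_{\ell^1}^2N(E).\]
In view of \eqref{eq:law}, we get $N(E)\ge\exp(-E^{-\alpha-2\veps})$ for small $E$.

\subsection*{The upper bound}
Fix $\veps<\alpha$ and a large constant $C_0$. Let $P$ be the Fourier projection onto $\{h\le C_0E\}$, and let $\mathcal U$ be the unit ball of its range. By Theorem~\ref{thm:bernstein},
\[\|f\|_{\ell^q}\le\kappa^\theta\quad(f\in\mathcal U),\qquad\text{where }\kappa\asymp E^{\alpha-\veps}.\]
Put $\bar v=\EE V(0)>0$ and $X=\{x\in\ZZ^d:|x|\le E^{-d-2}\}$. Let $V'$ be equal to $V$ on $X$ and to $\bar v$ elsewhere, and consider
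\[Z=\sup_{f\in\mathcal U}\sum_{x\in X}(\bar v-V(x))|f(x)|^2 .\]

For Hermitian $n\times n$ matrices $A_x$ and independent random signs, the matrix Khintchine inequality \cite[Ch.~4]{Tropp} states that $\EE\|\sum\pm A_x\|\le(2\log(2n)\|\sum A_x^2\|)^{1/2}$. We apply it to $A_x=P\delta_x\otimes P\delta_x$, for which $\|\sum A_x^2\|\le\|P\delta_0\|^2\le\kappa^{2\theta}$. After symmetrization we obtain
\[\EE Z\ll\kappa^\theta|\log E|^{1/2}\longrightarrow0 .\]

Define $Z'$ like $Z$, with $|f(x)|^2$ replaced by $\min(|f(x)|^2,A\kappa)$. The sum of $|f|^2$ over the set $\{|f|^2>A\kappa\}$ is at most $A^{1-q/2}$, so $|Z-Z'|\le\bar v/8$ if the constant $A$ is large. Moreover, $Z'$ is a convex function of $(V(x))_{x\in X}$ with Euclidean Lipschitz constant $(A\kappa)^{1/2}$. By Talagrand's inequality \cite[Ch.~4]{Ledoux}, a convex $1$-Lipschitz function of independent, uniformly bounded variables exceeds its mean by $t$ with probability $O(e^{-ct^2})$. Therefore
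\[\PP(Z>\bar v/2)\ll e^{-c/\kappa}.\]

Suppose that $Z\le\bar v/2$. For $f\in\ell^2$, write $f_1=Pf$ and $f_2=f-f_1$. Then
\[\tfrac12\bar v\|f_1\|^2\le2\langle V'f,f\rangle+2\|V'\|_\infty\|f_2\|^2,\qquad C_0E\|f_2\|^2\le\langle h(D)f,f\rangle .\]
Hence $H'=h(D)+V'\ge2E$, if $C_0$ is large and $E$ is small. Since $h$ is analytic, $H$ is bounded on $\ell^2$ with weight $e^{c|x|}$ for some $c>0$. Duhamel's formula then gives
\[|\langle(e^{-tH}-e^{-tH'})\delta_0,\delta_0\rangle|\ll t\exp(Ct-cE^{-d-2}).\]
We take $t=E^{-d-1}$ and use $\mathbf 1_{(-\infty,E]}(H)\le e^{t(E-H)}$. This yields
\[N(E)\le\PP(Z>\bar v/2)+2\exp(-E^{-d})\ll\exp(-cE^{-\alpha+\veps}),\]
which completes the proof. \qed

\section{Proof of Theorem~\ref{thm:bernstein}}\label{sec:bernstein}
Let $m$ be a large even integer. Write $f=\sum f_j$, using a smooth partition of unity on $\TT^d$ adapted to balls $B(\xi_j,E^{1/m})$. Interpolation between orthogonality in $\ell^2$ and the triangle inequality in $\ell^\infty$ gives
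\[\|f\|_{\ell^q}\ll\Big(\sum\|f_j\|_{\ell^q}^{q'}\Big)^{1/q'}\ll E^{-d\theta/m}\Big(\sum\|f_j\|_{\ell^q}^2\Big)^{1/2}.\]
Fix $j$ and translate $\xi_j$ to $0$. We regard $f_j$ as a band-limited function on $\RR^d$. Then $\|f_j\|_{\ell^q}\ll\|f_j\|_q$ and $\|f_j\|_{\ell^2}\asymp\|f_j\|_2$.

Let $h_0$ be the Taylor polynomial of $h$ of degree $m-1$ at $0$, so that $|h-h_0|\le C|\xi|^m$ on $\RR^d$. Put
\[p=1+cE^{-1}(h_0+2C|\xi|^m)\ge1+cE^{-1}(h+C|\xi|^m).\]
If $c$ is small, then $p\le2$ on the support of $\widehat{f_j}$. Let $K$ be an ellipsoid and $t=\sup_Kp$. On $K$ we have $h\ll tE$ and $|\xi|^m\ll tE$. If $tE$ is small, Lemma~\ref{lem:newton} gives $|K|\ll(tE)^{\alpha-1/m}$, and otherwise $|K|\ll(tE)^d$. In both cases $|K|\ll t^dE^{\alpha-1/m}$.

Choose $q>2$ with $d\theta\le\sigma(d,m)$, and apply Theorem~\ref{thm:poly} with $R\asymp1/E$ and $\theta/m$ in place of $\veps$. We get
\[\|f\|_{\ell^q}\ll E^{(\alpha-(d+2)/m)\theta}\|f\|_{\ell^2},\]
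and it remains to take $m\ge(d+2)/\veps$. \qed

\section{Preliminaries}\label{sec:prelim}
We use the following known facts. For (S1) and (S2), see \cite{BCR,YC}.
\begin{itemize}
\item[(S1)] Controlled sets are stable under Boolean operations, projections and closures. They have $O(1)$ connected components, and $\dim(\overline A\setminus A)<\dim A$. A controlled map has a controlled section, and is smooth outside a controlled set of smaller dimension. A controlled compact pair is the image, under a controlled homeomorphism, of one of $O(1)$ fixed simplicial pairs.
\item[(S2)] A controlled set of dimension $k$ in a ball of radius $O(1)$ has $k$-dimensional volume $O(1)$, and is covered by $O(\rho^{-k})$ balls of radius $\rho\le1$. Up to a controlled set of smaller dimension, it is the union of $O(1)$ controlled smooth graphs with gradient $O(1)$ over open subsets of coordinate $k$-planes.
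\item[(S3)] (Yomdin--Gromov, see \cite{Burguet}.) For fixed $n$, such a set is the union of $O(1)$ images of controlled maps defined on cubes $(0,1)^i$, $i\le k$, whose derivatives up to order $n$ are $O(1)$.
\item[(S4)] (Guth--Katz \cite{GK}, in its weighted form.) Given a finitely supported probability measure on $\RR^n$ and $D\ge1$, there is a non-zero polynomial $Q$ of degree at most $D$ such that each component of $\{Q\ne0\}$ has measure $O(D^{-n})$.
\item[(S5)] (Barone--Basu \cite{BB}.) If $\deg Q\le D$, a controlled set of dimension $k$ meets $O(D^k)$ components of $\{Q\neq0\}$. The constant does not depend on $D$.
\end{itemize}

\begin{lem}\label{lem:thin}
Let $A$ be a controlled set in a ball of radius $O(1)$. If its projections to the coordinate $(k+1)$-planes have measure $O(\delta)$, then $A$ lies within $O(\delta^{1/(k+1)})$ of a controlled set of dimension at most $k$.
\end{lem}

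\begin{proof}
Decompose a controlled subset of $\overline A$ of dimension $j>k$ into graphs, as in (S2). The domain of such a graph contains no ball of radius $C\delta^{1/(k+1)}$. Lift the segment joining a point of the domain to the nearest boundary point. This shows that the graph lies within $O(\delta^{1/(k+1)})$ of its frontier, a controlled subset of $\overline A$ of dimension less than $j$. Now iterate.
\end{proof}

\begin{defn}
Let $\beta$ be a $2$-form on a subset of $\RR^n$. A set $A$ is \emph{$\delta$-isotropic} for $\beta$ if $A\subset\pi(\widetilde A)$, where $\widetilde A$ is a controlled set in a ball of radius $O(1)$ in some $\RR^n\times\RR^{n'}$, $\pi$ is the projection to $\RR^n$, and
\[|\beta(\pi a,\pi b)|\ll\delta|a||b|\]
for all vectors $a,b$ tangent at one point to a smooth submanifold contained in $\widetilde A$.
\end{defn}

\begin{lem}\label{lem:isotropic}
Suppose that $n=2k$ and that the singular values of $\beta$ are at least $\lambda>0$ on $\pi(\widetilde A)$. Then the $\delta$-isotropic set $A$ lies within $O((\delta/\lambda)^{1/(2k+2)})$ of a controlled set of dimension at most $k$.
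\end{lem}

\begin{proof}
Let $\pi'$ be $\pi$ followed by the projection to a coordinate $(k+1)$-plane. By (S1) there is a controlled set $A'\subset\widetilde A$ of dimension at most $k+1$ with $\pi'(A')=\pi'(\widetilde A)$. Let $s$ be the least singular value of $\pi$ on a $(k+1)$-dimensional tangent space of $A'$.

Any $(k+1)$-dimensional subspace of $\RR^{2k}$ meets its image under the matrix of $\beta$ non-trivially. It therefore contains unit vectors $a,b$ with $|\beta(a,b)|\ge\lambda$. Hence $s^2\lambda\ll\delta$. The Jacobian of $\pi'$ on $A'$ is at most $s$, so $|\pi'(\widetilde A)|\ll(\delta/\lambda)^{1/2}$ by (S2). We conclude by Lemma~\ref{lem:thin}.
\end{proof}

\begin{lem}\label{lem:logder}
If $g$ is smooth and controlled on an open subset of $[-M,M]^d$, then $|\nabla g|\le\Lambda|g|$ outside a set of measure $O(M^{d-1}/\Lambda)$.
\end{lem}

\begin{proof}
By Fubini's theorem we may take $d=1$. Apart from finitely many points, the exceptional set consists of $O(1)$ intervals $I$ on which $g\ne0$. On $I$ the function $g$ satisfies a non-trivial polynomial equation $\sum a_i(t)g^i=0$ of bounded degree. Choose a subinterval of length $\gg|I|$ at distance $\gg|I|$ from the complex zeros of the non-zero $a_i$. There each $|a_i|$ is constant up to a bounded factor. At each point two non-zero terms of the equation are comparable, so $\log|g|$ stays within $O(1)$ of a set of $O(1)$ numbers. By continuity it varies by $O(1)$, whence $\Lambda|I|\ll1$.
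\end{proof}

The next lemma is a uniform version of the method of steepest descent. It requires no bound on the coefficients of the phase.

\begin{lem}\label{lem:phase}
Let $P$ be a real polynomial of degree $O(1)$ on $\RR^n$, and let $a$ be a fixed Schwartz function. Suppose that $|\nabla P|\ge\Lambda\ge1$ at every point of $\CC^n$ within distance $3$ of $\{x\in\operatorname{supp}a:|x|\le\Lambda\}$. Then $\int ae^{iP}=O(\Lambda^{-\infty})$.
\end{lem}

\begin{proof}
After a smooth truncation, $a$ is supported in $|x|\le\Lambda$. Write the constant $1$ as an integral of translates of $e^{-\Lambda|x|^2/16}\mathbf 1_{|x|\le1}$, and expand $a$ as a Fourier integral. Frequencies $|\tau|>\Lambda/2$ contribute $O(\Lambda^{-\infty})$. It is therefore enough to prove that
\[\int_Be^{W(x)}\,dx\ll e^{-\Lambda/16},\qquad W(z)=iP_1(z)-\tfrac{\Lambda}{16}\,z\cdot z,\]
where $B$ is the real unit ball and $P_1(z)=P(x_0+z)+\tau\cdot z$ satisfies $|\nabla P_1|\ge\Lambda/2$ on the complex ball $|z|\le2$.

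Along the unit vector field $i\overline{\nabla P_1}/|\nabla P_1|$, the function $\operatorname{Re}W$ decreases at rate at least $\Lambda/4$ in this ball. Flowing $B$ for unit time, we see that the cycle $\partial B$ is a boundary in the controlled compact set
\[X=\{z\in\CC^n:|z|\le2,\ \operatorname{Re}W(z)\le-\Lambda/16\}.\]
By (S1) it bounds a chain of $O(1)$ controlled simplices in $X$, and this chain has volume $O(1)$ by (S2). The form $e^Wdz_1\wedge\cdots\wedge dz_n$ is exact on $\CC^n$. By Stokes' formula for semialgebraic chains \cite[4.2.28]{Federer}, its integrals over $B$ and over this chain agree.
\end{proof}

\section{Proof of Theorem~\ref{thm:poly}}\label{sec:poly}
Let $\mathcal K$ be the supremum in the theorem. We may assume that $f\neq0$. Then $p\le3$ on a ball of radius $\gg1/R$, so $\mathcal K\gg R^{-d}$. In particular we may assume that $R$ is large.

Fix smooth compactly supported functions $\psi,\varrho$ with values in $[0,1]$, such that $\psi=1$ on $B(0,2)$, $\varrho=1$ on $[1,5/2]$, and $\varrho=0$ on $[3,\infty)$. Put
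\[\mu(\xi)=\psi(\xi)\varrho(p(\xi)),\qquad Tg(x)=\int e^{ix\cdot\xi}g(\xi)\mu(\xi)^{1/2}\,d\xi .\]
It suffices to show that
\begin{equation}\label{eq:local}
\|Tg\|_{L^q(B(0,R))}\ll R^{(2d+1)\veps}\mathcal K\|g\|_2 .
\end{equation}
Indeed, take a Schwartz function $\phi$ with $|\phi|\ge1$ on the unit ball and with spectrum in a small ball about $0$. Then $\mu=1$ on the spectrum of $\phi((\cdot-x_0)/R)f$. Apply the translates of \eqref{eq:local} to these functions, and sum the $q$th powers over an $R$-net of points $x_0$.

We shall study $Tg$ in a succession of curved coordinate systems. A \emph{chart} is a pair $(\kappa,\chi)$, where $\kappa$ is a polynomial diffeomorphism of $\RR^d$ with constant Jacobian $J=|\det d\kappa|$ and $\chi$ is a real polynomial, both of degree $O(1)$. In this chart we consider
\[F=e^{-i\chi}\,(Tg)\circ\kappa,\qquad\text{so that }\|F\|_\infty\ll\|g\|_2 .\]
Fix a real radial $\varphi\in C_c^\infty(B(0,1))$ equal to $1$ on $B(0,1/2)$. Let $L$ be a small power of $R$, to be chosen later. For $s\ge1$ define
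\[\cS_sF(x,\eta)=\int F(x+w/s)\varphi(w)e^{-iL\eta\cdot w}\,dw .\]
We measure it in the Wiener amalgam norm
\[\|G\|_{q,q'}=\Big(\int\Big(\int|G(x,\eta)|^{q'}d\eta\Big)^{q/q'}dx\Big)^{1/q}.\]
Write $\zeta=(x,\eta)$, $\omega=\sum d\eta_j\wedge dx_j$, and $\cB_A=B(0,A)\times B(0,A)$, where $1\le A\ll1$. For a given chart and scale $s$, let
\[\cT g(\zeta)=\cS_sF(\zeta)=\langle g,e_\zeta\rangle,\qquad \cM(\Omega)=\sup_{\|g\|_2\le1}\|\mathbf 1_\Omega\cT g\|_{q,q'}\quad(\Omega\subset\cB_A).\]
The set function $\cM$ is monotone and subadditive.

\begin{lem}\label{lem:gram}
Let $s\ge L$. There is a symmetric set $\cR\subset\cB_A\times\cB_A$, which is $L^{-1/2}$-isotropic for $\omega(\zeta)-\omega(\tilde\zeta)$, such that $\langle e_{\tilde\zeta},e_\zeta\rangle=O(L^{-\infty})$ outside $\cR$.
\end{lem}

\begin{proof}
Put $u=(\xi,\tau)\in\RR^{d+1}$ and
\[\Psi(y,\tilde y,u)=\xi\cdot(\kappa(y)-\kappa(\tilde y))-\chi(y)+\chi(\tilde y)+\tau p(\xi).\]
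Up to a constant, the inner product is the integral in $(w,\tilde w,u)$ with amplitude $\varphi(w)\varphi(\tilde w)\psi(\xi)\widehat\varrho(\tau)$ and phase
\[\Psi(x+w/s,\tilde x+\tilde w/s,u)-L\eta\cdot w+L\tilde\eta\cdot\tilde w .\]
Apply Lemma~\ref{lem:phase} with $\Lambda=L^{1/2}$. The integral is $O(L^{-\infty})$ unless there are complex vectors $w,\tilde w,u/\Lambda,a,\tilde a,b$, all $O(1)$, such that
\[\nabla_y\Psi=Ls(\eta+a/\Lambda),\qquad\nabla_{\tilde y}\Psi=-Ls(\tilde\eta+\tilde a/\Lambda),\qquad\nabla_u\Psi=\Lambda b .\]
These equations define a controlled set in the variables $\zeta,\tilde\zeta$ and the six auxiliary vectors. On any submanifold of it,
\[\frac{d\Psi}{Ls}=\Big(\eta+\frac a\Lambda\Big)\cdot d\Big(x+\frac ws\Big)-\Big(\tilde\eta+\frac{\tilde a}\Lambda\Big)\cdot d\Big(\tilde x+\frac{\tilde w}s\Big)+\frac bs\cdot d\Big(\frac u\Lambda\Big).\]
Taking the exterior derivative gives $\omega(\zeta)-\omega(\tilde\zeta)=O(1/\Lambda)$. Finally, we intersect the resulting set of pairs with its reflection.
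\end{proof}

\begin{defn}
Rotate $x$ and $\eta$ by the same orthogonal matrix, and write $x=(x',x'')\in\RR^l\times\RR^{d-l}$, where $0\le l\le d$. A \emph{plank} of width $r$ and degree $D_0$ is a set
\[\Pi=\big\{\zeta\in\cB_A:\|\nabla\Gamma(x')\|\le1,\ |x''-\Gamma(x')|\le r,\ |\eta'+\nabla\Gamma(x')^t\eta''-\nabla\Xi(x')|\le r\big\},\]
where $\Gamma:\RR^l\to\RR^{d-l}$ and $\Xi:\RR^l\to\RR$ are polynomials of degree at most $D_0$ with coefficients $O(r^{-D_0})$.
\end{defn}

The following lemma is the heart of the proof. It is important that $c$ and $D_0$ do not depend on the degree of the chart, although the implied constants do.

\begin{lem}\label{lem:key}
For every $\veps>0$ there are $c>0$ and $D_0$, depending only on $d$ and $\veps$, with the following property. If $s\ge L$, there is a plank $\Pi$ of degree $D_0$ and width $r\in[L^{-1/2},L^{-c}]$ such that
\[\cM(\cB_A)\ll r^{-\veps}\cM(\Pi)+O(L^{-\infty}).\]
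\end{lem}

We postpone its proof to Section~\ref{sec:key} and show that a plank can be straightened without loss. Set
\[\kappa_\Pi(y)=(y',\Gamma(y')+ry''),\qquad F^*(y)=e^{-iLs\Xi(y')}F(\kappa_\Pi(y)),\qquad s^*=rs/10 .\]
Then $F^*$ represents $Tg$ in a new chart, whose Jacobian is $r^{d-l}J$.

\begin{lem}\label{lem:rescale}
If $L^{-1/2}\le r\le1$ and $s\ge L^{D_0+5d}$, then
\[\|\mathbf 1_\Pi\cS_sF\|_{q,q'}\ll r^{(d-l)/q}\|\mathbf 1_{\cB_{100A}}\cS_{s^*}F^*\|_{q,q'}+O(L^{-\infty})\|F\|_\infty .\]
\end{lem}

\begin{proof}
Fix $y$ and put $G(\xi)=\cS_{s^*}F^*(y,\xi)$. Consider $(x,\eta)\in\Pi$ with $x=\kappa_\Pi(y+z/s^*)$ and $|z|\le1/4$. This forces $|y|\le A+2$. For $|w|\le1$ we have $\kappa_\Pi^{-1}(x+w/s)=y+(z+b(w))/s^*$, where
\[10\,b(w)=\big(rw',\ w''-s(\Gamma(x'+w'/s)-\Gamma(x'))\big).\]
Since $|b(w)|\le1/4$, we have $\varphi(z+b(w))=1$, and Fourier inversion gives
\[\cS_sF(x,\eta)=\Big(\frac L{2\pi}\Big)^d\int G(\xi)e^{iL\xi\cdot z}I(\xi)\,d\xi,\qquad I(\xi)=\int\varphi(w)e^{iL\Theta(w)}dw,\]
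with $\Theta(w)=\xi\cdot b(w)+s\,\Xi(x'+w'/s)-\eta\cdot w$.

The hypothesis on $s$ makes $L\Theta$ affine in $w$, up to an error which is $O(L^{-3d}(1+|\xi|))$ together with all its derivatives. At $w=0$,
\[\nabla_{w''}\Theta=\xi''/10-\eta'',\qquad\big|\nabla_{w'}\Theta+\nabla\Gamma(x')^t\nabla_{w''}\Theta-r\xi'/10\big|\le r .\]
If $|\xi|\ge100A$, it follows that $|\nabla\Theta|\gg r|\xi|$. Since $Lr\ge L^{1/2}$, integration by parts shows that these $\xi$ contribute $O(L^{-\infty})\|F\|_\infty$.

If $|\xi|\le100A$, we may replace $\nabla\Gamma(x')$ and $\nabla\Xi(x')$ by their values at $y'$, because $|x'-y'|\le1/s^*$. This gives
\[I(\xi)=e^{iLs\Xi(x')}\widehat\varphi\big(L(\eta-\ell(\xi))\big)+O(L^{-d}),\]
where the affine map $\ell$ does not depend on $z$. Put $G_0=G\mathbf 1_{|\xi|\le100A}$. The error term contributes $O(\|G_0\|_{q'})$. For the main term we use Minkowski's inequality to interchange the norms, and then the Hausdorff--Young inequality in $z$. Its norm in $L^q_zL^{q'}_\eta$ is
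\[\ll\Big(L^d\iint|G_0(\xi)|^{q'}\big|\widehat\varphi\big(L(\eta-\ell(\xi))\big)\big|^{q'}d\xi\,d\eta\Big)^{1/q'}\ll\|G_0\|_{q'} .\]
We raise this to the power $q$ and integrate in $y$. The factor $r^{d-l}$ is the Jacobian of $\kappa_\Pi$.
\end{proof}

The last ingredient concerns a single explicit function. It is proved in Section~\ref{sec:chirp}.

\begin{lem}\label{lem:chirp}
There is $\sigma=\sigma(d,m)>0$ with the following property. For any chart, the function $u=J^{-1/2}(\varphi e^{i\chi})\circ\kappa^{-1}$ satisfies
\[\|\widehat u\|_{L^2(\{p\le3\})}\ll(\sup_Kp)^{-\sigma}\]
for some ellipsoid $K$ with $|K|\asymp1/J$.
\end{lem}

\begin{proof}[Final part of the proof of Theorem~\ref{thm:poly}]
Let $\veps<1$. Take $c$ and $D_0$ from Lemma~\ref{lem:key}, and define $L$ by $L^{D_0+5d}=R^\veps$. We begin with $\kappa(y)=Ry$, $\chi=0$, $s=R$ and $A=1$. Then $F(x)=(L/2\pi)^d\int\cS_sF(x,\eta)\,d\eta$, and the region $|\eta|\ge1$ contributes $O(L^{-\infty})\|g\|_2$. Hence
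\[\|Tg\|_{L^q(B(0,R))}\ll\big(L^dJ^{1/q}\cM(\cB_A)+O(L^{-\infty})\big)\|g\|_2 .\]

As long as $s\ge R^\veps$, we apply Lemmas~\ref{lem:key} and~\ref{lem:rescale}. Up to $O(L^{-\infty})$, they bound $J^{1/q}\cM(\cB_A)$ by $O(r^{-\veps})$ times the same quantity in the next chart, where $s$ becomes $rs/10$ and $A$ becomes $100A$. Since $r\le L^{-c}$, the number of steps is bounded in terms of $d$ and $\veps$. All the charts therefore have degree $O(1)$. The product of the factors $r^{-\veps}$ is $O(R^\veps)$.

In the last chart we have $1\le s<R^\veps$, and we use the trivial bound $\cM(\cB_A)\ll\sup_\zeta\|e_\zeta\|_2$. For fixed $\zeta=(x,\eta)$, consider the chart
\[w\mapsto\kappa(x+w/s),\qquad w\mapsto\chi(x+w/s)+L\eta\cdot w,\]
whose Jacobian is $J_1=s^{-d}J$. If $u$ is the corresponding function in Lemma~\ref{lem:chirp}, then $e_\zeta=J_1^{-1/2}\mu^{1/2}\widehat u$. Thus
\[J^{1/q}\|e_\zeta\|_2\ll s^{d/q}J_1^{-\theta}(\sup_Kp)^{-\sigma}\ll R^{d\veps}\mathcal K .\]
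The errors are absorbed because $\mathcal K\gg R^{-d}$, and \eqref{eq:local} follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}\label{sec:key}
In this section we omit additive errors $O(L^{-\infty})$. We prove the following statement by induction on $j$.

\smallskip
\noindent$(\mathrm H_j)$ \emph{For every $\veps>0$ there are $c>0$ and $D_0$, depending only on $d$ and $\veps$, with this property. Let $L^{-1/2}\le\delta\le1$, and let $\Omega\subset\cB_A$ lie within $O(\delta)$ of a controlled set $Z$ of dimension at most $j$. Then $\cM(\Omega)\ll r^{-\veps}\cM(\Pi)$ for some plank $\Pi$ of degree $D_0$ and width $r\in[\delta,\delta^c]$.}
\smallskip

The lemma is the case $j=2d$, $\delta=L^{-1/2}$. If $j=0$, or if $\delta\gg1$, then $\Omega$ is covered by $O(1)$ sets $\{|x-x_0|\le\delta\}$, which are planks with $l=0$. So we assume that $j\ge1$ and that $\delta$ is small.

We say that passing from $\Omega$ to $\Omega'$ \emph{loses} $B$ if $\cM(\Omega)\ll B\cM(\Omega')$. Splitting $\Omega$ into $O(B)$ parts and keeping the best one loses $B$. Let $c_1$ be the exponent given by $(\mathrm H_{j-1})$ for $\veps/2$. Then we have the following stopping rule.

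\smallskip
\noindent$(*)$ \emph{The proof is complete once we reach a set within $O(\delta_1)$ of a controlled set of dimension less than $j$, with total loss at most $\delta_1^{-c_1\veps/2}$. Here $\delta\le\delta_1\le\delta^{c_2}$ for some $c_2=c_2(d,\veps)>0$.}
\smallskip

Fix $\nu>0$, sufficiently small in terms of $d$ and $\veps$. In exponents, the constants in $O(\cdot)$ depend only on $d$.

\subsection*{Step 1}
We first make the geometry of $Z$ uniform. By $(*)$ we may assume that $Z$ is a $j$-dimensional manifold in a ball of radius $O(1)$. At each point, consider the singular values of $\omega$ and of $dx$ on the tangent space. There are at most $4d$ of them. Hence one of the intervals $(t,t^\nu]$, with $t=\delta^{\nu^i}$ and $0\le i\le4d$, contains none. Let $2k$ and $l$ be the numbers of singular values of $\omega$ and of $dx$ which exceed $t^\nu$. Losing a constant, we pass to a controlled piece of $Z$ on which $t$, $k$ and $l$ are constant.

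By (S3) and $(*)$ we may assume that this piece is the image of a controlled map $\gamma$ on $(0,1)^j$, whose derivatives up to order $100/\nu$ are $O(1)$. Consider the parameters which are within $t^\nu$ of the boundary, or at which $d\gamma$ has a singular value below $t^\nu$. Their image has $j$-dimensional volume $O(t^\nu)$. Lemma~\ref{lem:thin} and $(*)$ dispose of it.

We cover the remaining parameters by balls of radius $t^{C\nu}$, with $C=C(d)$ large, and keep one of them. This loses $t^{-O(\nu)}$. Take its centre as the origin. Now $\Omega$ lies within $O(t)$ of the image of this ball. On the ball of radius $t^{4\nu}$, the form $\gamma^*\omega$ has $2k$ singular values $\gg t^{3\nu}$, and the others are $O(t)$. The same holds for $d(x\circ\gamma)$, with $l$ in place of $2k$.

Call a function \emph{tame} if its derivatives of order $n\le50/\nu$ are $O(t^{-O(\nu)(n+1)})$. The coordinate changes below come from the inverse function theorem or from flows of tame vector fields. They and their inverses are tame on balls of radius $t^{O(\nu)}$. If $C$ is large enough, these balls contain the one we have kept, and on a neighbourhood of the latter we have two facts.
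\begin{itemize}
\item A tame function of size $t^{1-O(\nu)}$ has gradient $O(t^{1/2-O(\nu)})$, by interpolation.
\item A tame function agrees with its Taylor polynomial of degree $\lceil10/\nu\rceil$ up to $O(t)$ in $C^1$. This polynomial has coefficients $O(t^{-O(1)})$.
\end{itemize}

\subsection*{Step 2}
Suppose that $k=0$. We show that $\Omega$ lies in a plank. Rotate $x$ so that the $l$ leading singular directions of $d(x\circ\gamma)(0)$ span the $x'$-plane. Then $\gamma$ can be expressed in tame coordinates $(x',w)$, with $w=0$ and $\nabla_{x'}x''=0$ at the centre. The minors of order $l+1$ of $d(x\circ\gamma)$ are $O(t)$, so $\nabla_wx''=O(t^{1-O(\nu)})$.

Put $\Gamma(x')=x''(x',0)$. Then $\|\nabla\Gamma\|\le1/2$, and $x''-\Gamma(x')$ is $O(t^{1-O(\nu)})$, with gradient $O(t^{1/2-O(\nu)})$. For $a=\eta'+\nabla\Gamma(x')^t\eta''$ we get
\[d(a\cdot dx')=d(\eta'\cdot dx'+\eta''\cdot d\Gamma)=\gamma^*\omega+O(t^{1/2-O(\nu)})=O(t^{1/2-O(\nu)}).\]
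This bounds both $\nabla_wa$ and the curl of $a(\cdot,0)$. The homotopy formula then gives a tame function $\Xi(x')$ with $a=\nabla\Xi+O(t^{1/3})$.

Replace $\Gamma$ and $\Xi$ by their Taylor polynomials. We find that $\Omega$ is contained in a plank of width $r=t^{1/4}$, whose degree depends only on $d$ and $\nu$. The loss so far is $t^{-O(\nu)}\le r^{-\veps}$, so this case is complete.

\subsection*{Step 3}
From now on $k\ge1$. We divide out the approximate kernel of $\gamma^*\omega$. Choose orthogonal coordinates $(v,w)\in\RR^{2k}\times\RR^{j-2k}$ in which the $v$-block of $\gamma^*\omega$ has inverse $O(t^{-3\nu})$. Define tame vector fields $X_i=\partial_{w_i}+b_i\cdot\nabla_v$ by requiring that $\gamma^*\omega(X_i,\cdot)$ vanish on the $v$-directions. The minors of order $2k+1$ are $O(t)$, so $\gamma^*\omega(X_i,\cdot)=O(t^{1-O(\nu)})$.

We now give the coordinates $(v,w)$ to the point reached from $(v,0)$ by the time-one flow of $\sum w_iX_i$. In these coordinates the contraction of $\gamma^*\omega$ with $w\cdot\nabla_w$ is $O(t^{1-O(\nu)}|w|)$. Let $\beta(v)$ be the restriction of $\gamma^*\omega$ to $w=0$. Since $\gamma^*\omega$ is closed, the homotopy formula expresses $\gamma^*\omega-\beta$ as the differential of a tame $1$-form of size $t^{1-O(\nu)}$. Consequently
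\begin{equation}\label{eq:reduce}
\gamma^*\omega=\beta(v)+O(t^{1/3}),
\end{equation}
and the singular values of $\beta$ are $\gg t^{3\nu}$. We replace $\gamma$ by its Taylor polynomial in $(v,w)$, which is controlled and still satisfies \eqref{eq:reduce}.

For each $\zeta\in\Omega$ choose measurably a parameter $(v(\zeta),w(\zeta))$ whose image is within $O(t)$ of $\zeta$. Put $\rho=t^{1/(20d)}$. We claim that
\begin{itemize}
\item[(a)] for each $x$, the set $\{v(x,\eta):(x,\eta)\in\Omega\}$ lies within $\rho$ of a controlled set of dimension at most $k$;
\item[(b)] the set $\{(v(\zeta),v(\tilde\zeta)):(\zeta,\tilde\zeta)\in\cR\cap\Omega^2\}$ lies within $\rho$ of a controlled set of dimension at most $2k$.
\end{itemize}
For (a), consider the set of $(v,w,e)$ with $x(\gamma(v,w))=x+te$ and $e=O(1)$. On it $dx=t\,de$, so \eqref{eq:reduce} shows that the set in (a) is $t^{1/3}$-isotropic for $\beta$.

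For (b), let $\widetilde\cR$ be the controlled set witnessing the isotropy of $\cR$. Consider the set of $(v,\tilde v,w,\tilde w,z,e)$ such that
\[z\in\widetilde\cR,\qquad e=O(1),\qquad(\gamma(v,w),\gamma(\tilde v,\tilde w))=\pi z+te .\]
Since $L^{-1/2}\le t$, the set in (b) is $t^{1/3}$-isotropic for $\beta(v)-\beta(\tilde v)$. Both claims now follow from Lemma~\ref{lem:isotropic}.

\subsection*{Step 4}
Next we extract orthogonal pieces. Tile $\RR^{2k}$ by cubes $\tau$ of side $\rho$, and let $\Omega_\tau=\{\zeta\in\Omega:v(\zeta)\in\tau\}$. Two cubes are \emph{linked} if $\Omega_\tau\times\Omega_{\tilde\tau}$ meets $\cR$. By (b), the products of linked cubes lie in an $O(\rho)$-neighbourhood $\cR'$ of a controlled set of dimension at most $2k$.

Put $B=t^{-\sqrt\nu}$. Let $Y$ be the controlled set of those $v$ for which some coordinate projection of the fibre $\cR'_v$ contains an interval of length $B\rho$. For $v\in Y$, the $\rho$-neighbourhood of $\cR'_v$ has measure $\gg B\rho^{2k}$. The $\rho$-neighbourhood of $\cR'$ has measure $O(\rho^{2k})$ by (S2). Hence $|Y|\ll1/B$.

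By Lemma~\ref{lem:thin}, the part of $\Omega$ with $v(\zeta)\in Y$ lies within $t^{-O(\nu)}B^{-1/(2k)}$ of a controlled set of dimension less than $j$. We have lost only $t^{-O(\nu)}$, so $(*)$ disposes of the cubes contained in $Y$.

If $v\notin Y$, then $\cR'_v$ meets $O(B^{2k})$ cubes. Each remaining cube is therefore linked to $O(B^{2k})$ others. We colour them so that distinct linked cubes have different colours, and keep one colour class. The total loss is now $t^{-O(\sqrt\nu)}$.

For a function $G$ on $\cB_A$, put $m_\tau=\|\cT^*(\mathbf 1_{\Omega_\tau}G)\|_2^2$. For a family $\cG$ of cubes from our class, define
\[\cM_0(\cG)^2=\sup\Big\{\sum_{\tau\in\cG}m_\tau\,:\,\|G\|_{q',q}\le1\Big\}.\]
By duality and Lemma~\ref{lem:gram}, we have $\cM_0(\cG)=\cM(\bigcup_{\tau\in\cG}\Omega_\tau)$ up to $O(L^{-\infty})$.

\subsection*{Step 5}
Finally we partition. Let $D$ be a large constant. A \emph{wall} is a family of cubes from our class whose centres lie within $10d\rho$ of the zero set of one non-zero polynomial of degree at most $D$. Let $W$ be the maximum of $\cM_0$ over all walls. We prove by induction on $\#\cG$ that
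\begin{equation}\label{eq:wall}
\cM_0(\cG)\le2(\#\cG)^\nu W .
\end{equation}

Fix $G$ with $\|G\|_{q',q}\le1$, and suppose that $m=\sum_{\tau\in\cG}m_\tau>0$. Give the centre of $\tau$ the weight $\frac12(m_\tau/m+1/\#\cG)$ and apply (S4). If the resulting wall carries half of $m$, then $m\le2W^2$ and we are done. Otherwise we group the other cubes into families $\cG_i$ according to the component containing them. With $m_i=\sum_{\tau\in\cG_i}m_\tau$, we have
\[\sum_im_i\ge m/2,\qquad m_i\ll D^{-2k}m,\qquad\#\cG_i\ll D^{-2k}\#\cG .\]
Here and in the rest of the proof of \eqref{eq:wall}, the constants do not depend on $D$.

Let $G_i$ be the restriction of $G$ to $\bigcup_{\tau\in\cG_i}\Omega_\tau$. By (a) and (S5), for each $x$ only $O(D^k)$ of the functions $G_i(x,\cdot)$ are non-zero. Since $1-q'/q=2-q'$, H\"older's inequality gives
\[\sum_i\|G_i\|_{q',q}^{q'}\ll D^{k(2-q')} .\]
Put $W_1=\max_i\cM_0(\cG_i)$, so that $m_i\le W_1^2\|G_i\|_{q',q}^2$. Then
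\[m\le2\sum_im_i^{1-q'/2}m_i^{q'/2}\ll(D^{-2k}m)^{1-q'/2}\,W_1^{q'}D^{k(2-q')}=m^{1-q'/2}W_1^{q'} .\]
The powers of $D$ cancel. By the inductive hypothesis,
\[m^{1/2}\ll W_1\ll D^{-2k\nu}(\#\cG)^\nu W,\]
and \eqref{eq:wall} follows when $D$ is large enough.

There are $O(\rho^{-2k})$ cubes, so by \eqref{eq:wall} we can pass to a wall with a further loss $t^{-O(\nu)}$. If $Q$ is its polynomial, the corresponding part of $\Omega$ lies within $t^{-O(\nu)}\rho$ of $\gamma(\{Q(v)=0\})$. This is a controlled set of dimension less than $j$. The total loss is $t^{-O(\sqrt\nu)}$, while $\rho=t^{1/(20d)}$. For small $\nu$ the rule $(*)$ applies, and $(\mathrm H_j)$ is proved. \qed

\section{Proof of Lemma~\ref{lem:chirp}}\label{sec:chirp}
We normalize Fourier transforms to be unitary. Suppose that $\|\widehat u\|_{L^2(\{p\le3\})}\ge1/M$, where $M$ exceeds a large constant. We must find $K$ with $\sup_Kp\le M^{C(d,m)}$.

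Call a quantity \emph{moderate} if it is at most $M^C$, and \emph{substantial} if it is at least $M^{-C}$, where $C$ depends only on $d$ and $m$. Constants depending on the degree of the chart are absorbed by a factor $M$.

\begin{defn}
A \emph{chirp} is a function $u$, vanishing outside $\gamma(W)$, such that
\[u(\gamma(v))\,|\det d\gamma(v)|^{1/2}=e^{iS(v)},\qquad v\in W .\]
Here $W\subset\RR^d$ is a controlled open set of moderate diameter, $\gamma$ is a controlled diffeomorphism onto its image, and $S$ is real, smooth and controlled. The \emph{cell} at $v$ is
\[\mathcal C(v)=\{(\gamma(v),\zeta):|d\gamma(v)^t\zeta-\nabla S(v)|\le1\}.\]
\end{defn}

Let $\mathcal F_i$ be the Fourier transform in the first $i$ variables, and put
\[\|u\|_{(i)}=\|\mathcal F_iu\|_{L^2(\{p\le3\})},\qquad p_i(z,\zeta)=p(\zeta_1,\ldots,\zeta_i,z_{i+1},\ldots,z_d).\]
We prove the following statement by induction on $i$.

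\smallskip
\noindent$(\mathrm C_i)$ \emph{If $u$ is a chirp and $\|u\|_{(i)}$ is substantial, then $p_i$ is moderate on $\mathcal C(v)$ for all $v$ in a set of substantial measure.}
\smallskip

The case $i=0$ is immediate. The case $i=d$ implies the lemma. Indeed, approximating $\varphi$ by a step function, we may replace it by the indicator of a cube. We then have a chirp with $\gamma=\kappa$, and its cells are ellipsoids of volume $\asymp1/J$.

\subsection*{Reductions}
The seminorm $\|\cdot\|_{(i)}$ is dominated by the $L^2$ norm. Also, since $\deg p\le m$, a moderate bound on a cell extends to any moderate dilate of it. The following operations are therefore permitted.
\begin{itemize}
\item[(i)] We may delete from $W$ a controlled set of measure $M^{-C}$, with $C$ large. We may also split $W$ into moderately many controlled pieces and keep one. By (S2) we may thus pass to a cube of substantial side, as small as we wish, a large dilate of which lies in $W$.
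\item[(ii)] By (i) and Lemma~\ref{lem:logder}, we may assume that a given controlled function $g$ satisfies $|\nabla g|\le M^C|g|$.
\item[(iii)] We may remove a moderate amplitude which is controlled or moderately Lipschitz, by approximating it with a step function. In the same way we may remove a moderate controlled term from $S$. By (ii), this changes the cells only moderately.
\item[(iv)] We may make a controlled change of the variable $v$ if its differential and the inverse differential are moderate. The Jacobian is removed by (iii).
\end{itemize}

Write $z=(y,z')$, where $y=z_i$. The level sets of $z'\circ\gamma$ are curves. After splitting $W$ and permuting coordinates, we may assume that they are tangent to a vector field $(1,X')$ with $X'=O(1)$, and that $v\mapsto(v_1,z')$ is injective. By (ii) this field is moderately Lipschitz. On a small cube we label each curve by its intersection $v'$ with a fixed hyperplane $\{v_1=\mathrm{const}\}$. This change of variables is permitted by (iv), and makes $z'$ a function of $v'$ alone.

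Applying (ii) to $\partial y/\partial v_1$ and shrinking the cube, we may assume that this derivative varies by at most a factor $2$ along each curve. Replace $v_1$ by the affine function of $y$ which runs from $0$ to $1$ along the curve. This is permitted by (ii) and (iv). We obtain
\[\gamma(s,v')=\big(y_0(v')+\rho(v')s,\ z'(v')\big).\]
Finally we apply (ii) to $S_{ss}$, pass to a small cube, and rescale it to the unit cube. Then $|S_{sss}|\le|S_{ss}|/2$, and hence
\[S=S_0(v')+S_1(v')s+\lambda(v')\phi(s,v'),\]
where $\phi=\phi_s=0$ at $s=0$, $1/2\le\phi_{ss}\le2$ and $|\phi_{sss}|\le1$.

Let $u'$ be the Fourier transform of $u$ in $y$, so that $\|u'\|_{(i-1)}=\|u\|_{(i)}$. Let $\xi$ be the dual variable, and put $\tau=\rho\xi-S_1$. In the coordinates $(\tau,v')$, and multiplied by the square root of the Jacobian, $u'$ becomes
\begin{equation}\label{eq:oned}
e^{i(S_0-\xi y_0)}\frac1{\sqrt{2\pi}}\int_0^1e^{i(\lambda\phi-\tau s)}ds .
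\end{equation}
In phase space, the transform sends $(y,z';\xi,\zeta')$ to $(\xi,z';-y,\zeta')$ and turns $p_i$ into $p_{i-1}$. A direct computation shows that the covector $dS+a\,ds+b\cdot dv'$ at $(s,v')$ is sent to
\begin{equation}\label{eq:covector}
d(S_0-\xi y_0)-s\,d\tau+\big(\nabla_{v'}(\lambda\phi)(s,v')+b\big)\cdot dv'\qquad\text{at }\ \tau=\lambda\phi_s(s,v')+a .
\end{equation}
We fix a large moderate number $M_1$ and split the range of $v'$ into two parts.

\subsection*{The case $|\lambda|\le M_1$}
We remove $\lambda\phi$ by (iii), pass to a cube again and rescale. We may thus assume that $\lambda=0$. The integral in \eqref{eq:oned} is then a Lipschitz function of $\tau$ which is $O(1/|\tau|)$. We truncate to moderate $\tau$ and use (iii). This replaces $u'$ by a chirp in the coordinates $(\tau,v')$, with phase $S_0-\xi y_0$.

By $(\mathrm C_{i-1})$ and \eqref{eq:covector}, there is a set of $(a,v')$ of substantial measure for which $p_i$ is moderate at $dS+a\,ds+b\cdot dv'$, for all $s\in(0,1)$ and $|b|\le1$. This value of $p_i$ is a polynomial in $a$ of degree at most $m$, and $a$ ranges over a moderate interval. By Fubini's theorem and Lagrange interpolation, the bound extends to all $|a|\le1$ for a substantial set of $v'$. This proves $(\mathrm C_i)$.

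\subsection*{The case $|\lambda|>M_1$}
Define $s^*$ by $\tau=\lambda\phi_s(s^*,v')$. Suppose that $s^*$ is at distance at least $|\lambda|^{-2/5}$ from $0$ and $1$. Splitting the integral at $|s-s^*|=|\lambda|^{-2/5}$, we get the stationary phase formula
\[\frac1{\sqrt{2\pi}}\int_0^1e^{i(\lambda\phi-\tau s)}ds=\frac{e^{\pm i\pi/4}e^{i(\lambda\phi(s^*,v')-\tau s^*)}}{|\lambda\phi_{ss}(s^*,v')|^{1/2}}+O(|\lambda|^{-3/5}).\]
The left side has norm $1$ in $L^2(d\tau)$, and so does the main term restricted to $0<s^*<1$. Their difference therefore has norm $O(|\lambda|^{-1/20})$. If $M_1$ is large, we may thus replace $u'$ by a chirp in the coordinates $(s^*,v')$, with phase
\[S'=S_0-\xi y_0+\lambda\phi(s^*,v')-\tau s^* .\]
Its differential $dS'$ is given by \eqref{eq:covector} with $s=s^*$ and $a=b=0$.

By $(\mathrm C_{i-1})$, Lemma~\ref{lem:logder} and (S2), there is a ball $U$ of substantial radius such that $p_{i-1}$ is moderate on the cells over $U$, and $|\nabla(\lambda\phi_s)|\le M^C|\lambda|$ on $U$. Take $(s,v')$ in the concentric ball of half the radius. Let $|b|\le1$, and let $|a|$ be at most a small substantial number. The base point in \eqref{eq:covector} satisfies $|s^*-s|\le2|a/\lambda|$, so it lies in $U$. The difference between the covector \eqref{eq:covector} and $dS'$ is
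\[(s^*-s)\,d\tau+\big(\nabla_{v'}(\lambda\phi)(s,v')-\nabla_{v'}(\lambda\phi)(s^*,v')+b\big)\cdot dv' .\]
By the bound on $\nabla(\lambda\phi_s)$, this is moderate in the coordinates $(s^*,v')$. Hence $p_i$ is moderate at $dS+a\,ds+b\cdot dv'$. As $\deg p\le m$, the same holds for all $|a|\le1$. This proves $(\mathrm C_i)$ and the lemma. \qed

\section{Remarks and an Example}\label{sec:remarks}
Theorem~\ref{thm:main} reduces the computation of a Lifshitz exponent to algebra. We illustrate this with a symbol which vanishes on a hypersurface.

\begin{ex}
Let $h=g^2$, where $g$ is real-analytic, $\nabla g\ne0$ on $\{g=0\}$, and this hypersurface has non-vanishing Gaussian curvature. One may take $g=\cos\xi_1+\cdots+\cos\xi_d-a$, with $a$ slightly smaller than $d$. A weight is admissible precisely when every monomial of $g$ has weight at least $1/2$. Normal and tangential coordinates give the admissible weight $(1/2,1/4,\ldots,1/4)$.

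Conversely, in any linear coordinates the bordered Hessian
\[\begin{pmatrix}0&\nabla g^t\\ \nabla g&\nabla^2g\end{pmatrix}\]
is invertible, so some term of its determinant is non-zero. With $w_0=0$, each of the $d+1$ entries in that term gives an inequality $w_i+w_j\ge1/2$. Adding them, we find $\sum w_j\ge(d+1)/4$. Hence
\[N(E)=\exp\big(-E^{-(d+1)/4+o(1)}\big),\]
although $|\{h\le E\}|\asymp E^{1/2}$ in every dimension.
\end{ex}

\begin{rem}
Condition \eqref{eq:law} is used only for the lower bound on $N(E)$. We have treated scalar lattice operators. Continuous operators as in \cite{KW}, where several Floquet eigenvalues may meet at a band edge, are not covered by Theorem~\ref{thm:main}.
\end{rem}

The argument of Section~\ref{sec:poly} works for every $q$. The restriction to $q$ near $2$ in Theorem~\ref{thm:bernstein} is necessary in general, since for large $q$ a function whose Fourier transform fills the whole sublevel set can do better than one adapted to a convex subset. Lemma~\ref{lem:chirp} is not precise enough to describe this transition, and we leave the following open.

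\begin{que}
Let $S$ be a controlled subset of the unit ball and let $q>2$. Is the norm of the Fourier projection onto $S$, from $L^2(\RR^d)$ to $L^q(B(0,R))$, at most $C_\veps R^\veps\sup_K|K\cap S|^{1/2}|K|^{-1/q}$, where $K$ ranges over all ellipsoids?
\end{que}

\end{document}
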